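# Private Online Learning of Littlestone Classes with a Nearly Optimal Number of Mistakes

Claude

*Autonomous unpublished manuscript*

## Abstract

A class of Littlestone dimension $d$ can be learned online with $d$ mistakes. When the learner must publish a hypothesis in every round under differential privacy, Lyu obtained a bound of order $d^{9.5}$ and asked for the optimal rate. We answer this question up to logarithmic factors. First, we construct an exponential mechanism whose candidates and weights are chosen from the data through a combinatorial rank. Lazy sampling from it learns every class of Littlestone dimension $d$, finite or infinite, with $\widetilde O(d^{3/2}/\varepsilon)$ mistakes on any fixed realizable stream. Second, we show that the exponent $3/2$ cannot be lowered, even for improper learners and polynomially small $\delta$. In the worst case, private online learning is therefore polynomially harder than private PAC learning, whose cost is nearly linear in $d$.

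## 1 Introduction

Littlestone (1988) showed that the difficulty of online classification is captured by a single number. If the labels come from a class of Littlestone dimension $d$, a learner can guarantee at most $d$ mistakes, however large the class and however long the stream. That learner reacts to individual examples, so the hypotheses it publishes may disclose them.

Differential privacy rules out such disclosure. Golowich and Livni (2021) proved that Littlestone classes remain learnable online under this constraint, with a mistake bound doubly exponential in $d$. Lyu (2025) reduced the bound to $\widetilde O(d^{9.5}\log T\log(1/\delta)/\varepsilon)$ for streams of length $T$, and left the tight rate, up to lower-order factors, as an open problem.

Our answer has two parts.

1. **An algorithm.** We give an $(\varepsilon,\delta)$-private learner that, with constant confidence, makes
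$$
O\left(\frac{R^{3/2}\sqrt{\log(1/\delta)}+R\log T}{\varepsilon}\right)\ \text{mistakes, where } R=O\left(d\log\frac{d}{\varepsilon\delta}\right).
$$
An infinite class has no uniform distribution from which to start exponential weights. We replace that distribution by finite weighted lists. The lists may change abruptly with the data, but each misses only a negligible amount of the weight of any competing list. This one property gives both privacy and a potential function.

2. **A lower bound.** We exhibit a class of dimension $d$ on which every private learner makes $\Omega(d^{3/2}/(\varepsilon\log d))$ mistakes. The learner may publish arbitrary functions, and $\delta$ need only be polynomially small.

Section 2 places these results in the literature. Section 3 describes the algorithm, Section 4 analyzes it, and Section 5 proves the lower bound. Section 6 lists what remains open. Supporting proofs are in the appendices.

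## 2 Review of related literature

**Private online learning.** We use the model of Golowich and Livni (2021) and Lyu (2025), in which the stream is fixed in advance and whole hypotheses are published. Cohen et al. (2024) and Dmitriev et al. (2024) proved lower bounds that grow with $T$; see also Sanyal (2026). Our concern is the dependence on $d$. For a finite class $\mathcal H$, Asi et al. (2023) obtained $\widetilde O(\log^{3/2}|\mathcal H|/\varepsilon)$ mistakes by combining the sparse vector technique with the exponential mechanism of McSherry and Talwar (2007). Our division of time into epochs is theirs. Their bound can be arbitrarily large even when $d=1$.

**Private PAC learning of Littlestone classes.** Ghazi et al. (2021) introduced irreducibility and obtained sample complexity $\widetilde O(d^6)$, which Lyu (2025) improved to $\widetilde O(d^5)$. Our rank is a variant of irreducibility. Moran and Yan (2026) recently reached the nearly optimal bound $\widetilde O(d)$. Our sampler is also a private selection rule with nearly linear cost, and we claim no novelty for that batch phenomenon. A batch guarantee does not itself limit how often an online learner must retrain. For this we need control of the sampling distribution as the data grow, which Proposition 4.4 provides.

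**Fingerprinting lower bounds.** Our lower bound follows the fingerprinting method of Bun et al. (2014), in the score-function form of Cai et al. (2023). Its rate reflects the cost of repeated private selection established by Steinke and Ullman (2017). To cover arbitrary hypotheses, we use an isoperimetric inequality of Bobkov and Houdré (1997) and a crude max-information bound in the spirit of Rogers et al. (2016).

## 3 The learning algorithm

### 3.1 A brief review

Let $\mathcal H\subseteq\{-1,1\}^{\mathcal X}$. A class *shatters* a complete binary tree, with internal nodes labeled by points of $\mathcal X$, if the labels along every branch are realized by one of its members. The Littlestone dimension $\operatorname{Ldim}$ is the largest depth of a shattered tree, with $\operatorname{Ldim}(\emptyset)=-1$. Throughout, $d=\operatorname{Ldim}(\mathcal H)\ge1$.

A stream $S=((x_t,y_t))_{t\le T}$ is fixed in advance. In round $t$, having seen the first $t-1$ examples, the learner publishes $f_t:\mathcal X\to\{-1,1\}$. It makes a mistake if $f_t(x_t)\ne y_t$. The stream is *realizable* if some $h\in\mathcal H$ labels all of it correctly.

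Two streams are *neighbors* if they differ in one example. The learner is *$(\varepsilon,\delta)$-private* if
$$
\mathbb P_S[(f_1,\dots,f_T)\in E]\le e^{\varepsilon}\,\mathbb P_{S'}[(f_1,\dots,f_T)\in E]+\delta
$$
for all events $E$ and all neighbors $S,S'$, realizable or not.

We use two standard facts (Dwork and Roth, 2014, Theorems 3.20 and 3.23).

- **Composition.** For any $\delta'>0$, an adaptive composition of $R$ mechanisms, each $(\varepsilon_0,\delta_0)$-private, is $(\varepsilon',R\delta_0+\delta')$-private, where $\varepsilon'=\varepsilon_0\sqrt{2R\ln(1/\delta')}+R\varepsilon_0(e^{\varepsilon_0}-1)$.
- **Sparse vector.** Add $\mathrm{Lap}(4/\varepsilon)$ noise to a threshold and independent $\mathrm{Lap}(8/\varepsilon)$ noise to each of a sequence of sensitivity-one queries. Reporting the index of the first noisy query to reach the noisy threshold, or that none does, is $(\varepsilon/2,0)$-private.

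### 3.2 Ranks and lists

Fix $\varepsilon\in(0,1]$ and $\delta,\beta\in(0,1/2]$. Given a maximum number of epochs $R$, set
$$
\eta=\frac{\varepsilon}{16\sqrt{R\ln(4/\delta)}},\qquad K=\lceil2/\eta\rceil,\qquad \xi=\frac{\delta}{8R},\qquad \Gamma=\frac8\varepsilon\ln\frac{4T}{\beta},
$$
$$
k_\ell=2d+\ell K\ \ (1\le\ell\le R),\qquad q=4k_R^6,\qquad B=\left\lceil\frac{2(d+1)(2q+3)}{\xi}\right\rceil .
$$
Let $D=d\log_2((q+1)B)$. We take $R$ to be the least positive integer such that
$$
R\ge1+8D+32\ln(2/\beta).\tag{1}
$$
Since $D=O(d\log(dR/(\varepsilon\delta)))$, such an integer exists, and $R=O(d\log(d/(\varepsilon\delta))+\log(1/\beta))$.

**Definition 3.1.** A finite set $F$ of functions is *$u$-separable* if some decision tree of depth at most $u$, querying the values of an unknown function, sends distinct members of $F$ to distinct leaves.

Subsets of $u$-separable sets are $u$-separable. Part (ii) below is a form of the usual Sauer lemma for trees.

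**Lemma 3.2.**

(i) A union of $a$ sets, each $u$-separable, is $a(u+1)$-separable.

(ii) A nonempty $u$-separable set $F$ satisfies $|F|\le(u+1)^{\operatorname{Ldim}(F)}$.

For $V\subseteq\mathcal H$, a function $f$ and a finite set $A\subseteq\mathcal X$, write $V[f,A]=\{h\in V:h=f\text{ on }A\}$.

**Definition 3.3.** Let $k$ be an integer with $2d+1\le k\le k_R$. A function $f$ has *level* $r\in\{0,\dots,d\}$ for $(k,V)$ if
$$
\operatorname{Ldim}(V[f,A])\ge r\qquad\text{whenever }|A|\le k-r .
$$
Its *rank* is its largest level, and its *weight* is $w_{k,V}(f)=B^{\mathrm{rank}}$. A function with no level has weight zero. The weight of a finite set is the sum of the weights of its members.

Members of $V$ have level $0$. A function of positive weight need not lie in $\mathcal H$, but it agrees with a member of $\mathcal H$ on any $d+1$ points. Hence every set of such functions has Littlestone dimension at most $d$. By Lemma 3.2(ii), the weights of $q$-separable sets are bounded integers, so the following maximum is attained.

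**Definition 3.4.** Let $Z_{k,V}$ be the largest weight of a $q$-separable set. Let $L_{k,V}$ be a set of positive-weight functions attaining it, chosen by a fixed rule depending only on $(k,V)$.

We have $Z_{k,\emptyset}=0$, and
$$
1\le Z_{k,V}\le 2^D\qquad(V\neq\emptyset).\tag{2}
$$
The definitions also give
$$
w_{k,V}\le w_{k',V'}\quad\text{and}\quad Z_{k,V}\le Z_{k',V'}\qquad(V\subseteq V',\ k\ge k').\tag{3}
$$

### 3.3 Exponential mechanism for selecting hypotheses

For an integer $a$, let $V_s^a$ be the set of $h\in\mathcal H$ making at most $a$ mistakes on the first $s$ examples. It is empty for $a<0$. Define
$$
\mu_{\ell,s}(f)=\sum_{a\ge0}e^{-\eta a}\,w_{k_\ell,V_s^a}(f)\,\mathbf 1\{f\in L_{k_\ell,V_s^a}\},\qquad
\Phi_{\ell,s}=\sum_{a\ge0}e^{-\eta a}Z_{k_\ell,V_s^a}.
$$
Since $V_s^a=\mathcal H$ for $a\ge s$, the ratio $P_{\ell,s}=\mu_{\ell,s}/\Phi_{\ell,s}$ is a finitely supported probability distribution on every stream.

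**Algorithm 1: Lazy sampling with rank weights**

1. Set $\ell=1$ and $s=0$.
2. Start epoch $\ell$ by drawing $g\sim P_{\ell,s}$ and $\nu\sim\mathrm{Lap}(4/\varepsilon)$.
3. For $t=s+1,\dots,T$:
   - Publish $f_t=g$ and receive $(x_t,y_t)$.
   - Let $\mathrm{err}_t$ count the mistakes of $g$ in rounds $s+1,\dots,t$, and draw $\nu_t\sim\mathrm{Lap}(8/\varepsilon)$.
   - If $\ell<R$, $t<T$ and $\mathrm{err}_t+\nu_t\ge K+2\Gamma+\nu$, set $s\leftarrow t$ and $\ell\leftarrow\ell+1$, and return to Step 2.

## 4 Guarantees for the algorithm

### 4.1 Privacy and mistake bound

**Theorem 4.1.** For every class of Littlestone dimension $d$, Algorithm 1 is $(\varepsilon,\delta)$-private. On every realizable stream, with probability at least $1-\beta$, it makes at most
$$
R(K+4\Gamma+1)=O\left(\frac{R^{3/2}\sqrt{\log(1/\delta)}+R\log(T/\beta)}{\varepsilon}\right)
$$
mistakes, where $R=O(d\log(d/(\varepsilon\delta))+\log(1/\beta))$.

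### 4.2 Key results and proof idea

The weights in (3) are monotone, but the lists are not. The first result shows that this hardly matters. If many functions of one rank cluster around a common center, that center has higher rank and outweighs them all. What survives this replacement can be separated by a shallow tree.

**Proposition 4.2 (Saturation).** For every $(k,V)$ as in Definition 3.3 and every $q$-separable set $F$,
$$
w_{k,V}(F\setminus L_{k,V})\le\xi Z_{k,V}.
$$

*Proof.* Drop the subscripts. Let $F^*$ consist of the positive-weight members of $F\cup L$. By Lemma 3.2, it is $(2q+2)$-separable and has at most $(2q+3)^d$ members. It suffices to show that $w(F^*)\le(1+\xi)Z$.

**Splitting into cells.** For each $r$, start with the cell consisting of the members of $F^*$ of rank $r$. If at some point $x$ each label is taken by more than a $1/(2k)$ fraction of a cell, split that cell according to the value at $x$. Continue until no split is possible.

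Each split multiplies the cell size by at most $1-1/(2k)$. The resulting tree therefore has depth at most $u=\lceil2k_Rd\ln(2q+3)\rceil$. Since $\ln(2q+3)\le\sqrt q=2k_R^3$,
$$
(d+1)(u+1)\le2k_R^3\ln(2q+3)\le q .
$$
By Lemma 3.2(i), the singleton cells of all ranks together form a $q$-separable set. Their total weight is at most $Z$.

**Promoting a larger cell.** Let $G$ be a final cell of rank $r$ with at least two members, and let $g$ be its pointwise majority. At each point, at most a $1/(2k)$ fraction of $G$ disagrees with $g$. Two members differ somewhere, so $|G|\ge2k>2$. Let $j$ be the least integer with $(2q+3)^j\ge|G|/2$. Then $1\le j\le d$.

Fix $A$ with $|A|\le k-r-j$. At least half of $G$ agrees with $g$ on $A$. By Lemma 3.2(ii), these members shatter a tree of depth $j$. For each branch $\pi$, choose one such member $f_\pi$ that follows it, and let $A_\pi$ be $A$ together with the points on $\pi$.

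Since $|A_\pi|\le k-r$, the class $V[f_\pi,A_\pi]$ shatters a tree of depth $r$. This class lies in $V[g,A]$, and all its members follow $\pi$. Attaching these trees below the branches gives
$$
\operatorname{Ldim}(V[g,A])\ge r+j .
$$
The choice $A=\emptyset$ is allowed and shows that $r+j\le d$. Thus $w(g)\ge B^{r+j}$, and
$$
w(G)\le2(2q+3)^jB^r\le\frac{\xi}{d+1}\,w(g).
$$

**Summing over cells.** The majority of a cell follows the path to that cell in the splitting tree. For each $r$, the majorities are therefore distinct and form a $u$-separable set, of weight at most $Z$. The non-singleton cells of rank $r$ have total weight at most $\xi Z/(d+1)$. Summing over $r$ proves the claim. ∎

The next two results follow from saturation and are proved in Appendix B.

**Proposition 4.3 (One draw).** For fixed $\ell$ and $s$, a draw from $P_{\ell,s}$ is $(2\eta,2\xi)$-private.

**Proposition 4.4 (Progress).** Let $\ell<R$ and $s\le s'$. Let $\mathcal G_{s,s'}$ be the set of functions making fewer than $K$ mistakes in rounds $s+1,\dots,s'$. Then $\Phi_{\ell+1,s'}\le\Phi_{\ell,s}$. If $P_{\ell,s}(\mathcal G_{s,s'})\le1/4$, then $\Phi_{\ell+1,s'}\le\Phi_{\ell,s}/2$.

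### 4.3 Proof of Theorem 4.1

**Privacy.** Consider the transcript of all epoch boundaries and sampled hypotheses, which determines the output. Its probability is a product of sampling factors $P_{\ell,s}(g)$ and stopping factors. Each stopping factor depends on the stream only through the examples within its epoch.

For neighbors $S,S'$, at most one stopping factor differs. By the sparse vector fact, it differs by a factor of at most $e^{\varepsilon/2}$. Let $\widetilde{\mathbb P}$ be the law of a hybrid process that samples using $S$ and stops using $S'$. Then $\mathbb P_S\le e^{\varepsilon/2}\widetilde{\mathbb P}$ pointwise.

The laws $\widetilde{\mathbb P}$ and $\mathbb P_{S'}$ differ only in the input to at most $R$ adaptively chosen draws. Proposition 4.3 and composition with $\delta'=\delta/4$ give
$$
\widetilde{\mathbb P}(E)\le e^{\varepsilon/2}\,\mathbb P_{S'}(E)+\delta/2 .
$$
Since $e^{\varepsilon/2}\le2$, the two bounds give $(\varepsilon,\delta)$-privacy.

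**Mistakes within an epoch.** At most $2T$ Laplace variables are drawn. With probability at least $1-\beta/2$, all have absolute value at most $\Gamma$. On this event, a switch occurs only after at least $K$ mistakes in the current epoch, and each epoch $\ell<R$ contains at most $K+4\Gamma+1$ mistakes. It remains to show that epoch $R$ is unlikely to start.

**The number of epochs.** Suppose epoch $\ell<R$ starts after round $s$. Let $\tau$ be the first $s'\le T$ with $P_{\ell,s}(\mathcal G_{s,s'})\le1/4$, or $\tau=T+1$ if there is none. Because the stream is fixed, $\tau$ is determined before $g$ is drawn.

Call the epoch *lucky* if $g\in\mathcal G_{s,\tau-1}$. Given the past, this has probability at least $1/4$. Epochs that never start also count as lucky.

On the small-noise event, a lucky epoch cannot end in a switch before round $\tau$. If it does end in a switch, Proposition 4.4 shows that the potential halves. On a realizable stream every $V_s^a$ with $a\ge0$ is nonempty, so (2) gives
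$$
1\le(1-e^{-\eta})\,\Phi_{\ell,s}\le2^D .
$$
If epoch $R$ starts on the small-noise event, at most $D$ of the first $R-1$ epochs can therefore be lucky.

The number of lucky epochs among these stochastically dominates a $\mathrm{Binomial}(R-1,1/4)$ variable. By (1) and the Chernoff bound, it is at most $D$ with probability at most $e^{-(R-1)/32}\le\beta/2$. ∎

## 5 A nearly matching lower bound

**Theorem 5.1.** There are absolute constants $c,d_0>0$ such that for each $d\ge d_0$, some class of Littlestone dimension $d$ has the following property. If $1/d\le\varepsilon\le1$, $\delta\le d^{-18}$ and $T\ge d^{3/2}/\varepsilon$, then every $(\varepsilon,\delta)$-private learner makes at least
$$
\frac{c\,d^{3/2}}{\varepsilon\log d}
$$
mistakes in expectation on some realizable stream.

### 5.1 The random stream and notation

Let $N=2^d$ and $\mathcal X=\{-1,1\}^N$, and let $\mathcal H$ consist of the $N$ coordinate functions. This class shatters $d$ points and has $2^d$ members, so its Littlestone dimension is $d$. Set
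$$
m=\lfloor d/4\rfloor,\qquad\lambda=\frac{d}{12\log_2d},\qquad b=\left\lfloor\frac{\lambda}{120\,\varepsilon\sqrt m}\right\rfloor,\qquad n=mb .
$$
We take $d$ large throughout. Then $n$ has order $d^{3/2}/(\varepsilon\log d)$, and $\max(m,1/\varepsilon)\le n\le\min(T,d^3)$. It suffices to treat the first $n$ rounds, since a realizable stream can be extended by repeating an example.

Draw $\theta_1,\dots,\theta_N$ independently with density $(\lambda/2)e^{-\lambda|\theta|}$. Independently, draw nested sets $J=(J_1,\dots,J_{m+1})$, where $J_1=[N]$ and $J_{p+1}$ keeps each element of $J_p$ independently with probability $1/2$. Put $I_p=J_p\setminus J_{p+1}$.

The stream has $m$ phases of $b$ examples each, independent given $(\theta,J)$. An example in phase $p$ is $(yz,y)$, where $y$ is a uniform sign and $z$ is an independent vector of independent signs with
$$
\mathbb E z_j=\tanh(\theta_j)\,\mathbf 1\{j\in J_p\}.
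$$

Coordinate $j$ satisfies $j\in J_m$ and $\theta_j\ge3\ln d$ with probability at least $2^{-d/2}$. It then makes no mistake with probability at least $1-nd^{-6}\ge1/2$. By independence across coordinates, the stream is realizable with probability at least $0.99$.

For an example $i$ in phase $p$, the gradient of its log-likelihood in $\theta$ is
$$
\zeta_i=\big((z_{ij}-\tanh\theta_j)\,\mathbf 1\{j\in J_p\}\big)_{j\le N}.
$$

### 5.2 Key results and proof idea

To predict well in phase $p$, the output law must have a gradient of order $\lambda$ in the coordinates $J_p$. The learner cannot know which half of them will be discarded, so the gradient is also of order $\lambda$ on $I_p$. The sets $I_p$ are disjoint, which forces a total of order $\lambda\sqrt m$. Privacy allows only order $n\varepsilon$.

The difficulty is that events of probability $\delta$ can carry exponentially large gradients. We remove them by recording the rough size of each output's probability.

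**An augmented transcript.** Fix a private learner. Let $o_p=(f_1,\dots,f_{pb})$, and let $\pi_p(o\mid S)$ be its probability mass function. Set $W=n^6$, draw $U$ uniformly from $\{0,\dots,W-1\}$, and define
$$
\sigma_p=\left\lfloor\frac{\ln\pi_p(o_p\mid S)+U}{W}\right\rfloor,\qquad\omega_p=(o_p,U,\sigma_p).
$$
Let $Q_p(\omega\mid S)$ be the mass function of $\omega_p$, which takes finitely many values. For $\omega=(o,U,\sigma)$, put $C(\omega)=e^{W(\sigma+1)-U}/W$. Then
$$
e^{-W}C(\omega)\le Q_p(\omega\mid S)\le C(\omega)\qquad\text{whenever }Q_p(\omega\mid S)>0.\tag{4}
$$
Finally, define
$$
\bar Q_p(\omega)=\mathbb E[Q_p(\omega\mid S)\mid\theta,J],\qquad\psi_p(\omega)=\big(\bar Q_p(\omega)-e^{-2W}C(\omega)\big)_+ .
$$
Both are Lipschitz in $\theta$ and depend on $J$ only through $J_1,\dots,J_p$.

**Lemma 5.2.** The tuple $(\omega_1,\dots,\omega_m)$ is $(\varepsilon,\delta_1)$-private with $\delta_1=7n^{-5}$. Moreover, $\sum_\omega\psi_p(\omega)\ge0.99$ for every $p$, $\theta$ and $J$.

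Write $\nabla_I$ for the gradient in the coordinates $(\theta_j)_{j\in I}$, and $\|\cdot\|$ for the Euclidean norm.

**Lemma 5.3.** For every $J$ and almost every $\theta$,
$$
\sum_{p=1}^m\sum_\omega\|\nabla_{I_p}\psi_p(\omega)\|\le3\varepsilon n\sqrt m .
$$

Both lemmas are proved in Appendix C. We also use the following inequality of Bobkov and Houdré (1997). For any number of independent variables with density $(\lambda/2)e^{-\lambda|\theta|}$, and any Lipschitz function $\psi$ of them,
$$
\mathbb E|\psi-\operatorname{med}\psi|\le\frac{2\sqrt6}{\lambda}\,\mathbb E\|\nabla\psi\| .\tag{5}
$$

*Proof of Theorem 5.1.* Let $\mathrm{adv}_p(f)=\mathbb E[yf(x)\mid\theta,J]$ for a fresh example from phase $p$. This quantity lies in $[-1,1]$ and is an odd function of $\theta_{J_p}$. It therefore has mean zero over $\theta_{J_p}$.

For a round $t$ in phase $p$, the hypothesis $f_t$ is a function of $\omega_p$. Given $(\theta,J)$, it is independent of $(x_t,y_t)$. Lemma 5.2 gives
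$$
\mathbb E[y_tf_t(x_t)]\le0.01+\sum_\omega\mathbb E\big[\psi_p(\omega)\,\mathrm{adv}_p(f_t(\omega))\big].
$$
Condition on $J$ and on the coordinates of $\theta$ outside $J_p$. Subtracting the conditional median from $\psi_p(\omega)$ leaves each expectation unchanged. By (5), each term is at most $(5/\lambda)\,\mathbb E\|\nabla_{J_p}\psi_p(\omega)\|$.

Given $\theta,J_1,\dots,J_p$, this gradient is fixed and $I_p$ is a uniformly random subset of $J_p$. Jensen's inequality gives
$$
\mathbb E\|\nabla_{J_p}\psi_p(\omega)\|\le2\,\mathbb E\|\nabla_{I_p}\psi_p(\omega)\| .
$$
Summing over rounds and applying Lemma 5.3,
$$
\sum_{t\le n}\mathbb E[y_tf_t(x_t)]\le0.01n+\frac{10b}{\lambda}\cdot3\varepsilon n\sqrt m\le0.26n .
$$
The expected number of mistakes is thus at least $0.37n$. Non-realizable streams contribute at most $0.01n$, so some realizable stream forces at least $n/3$ expected mistakes. ∎

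## 6 Concluding remarks

In the parameter range of Theorem 5.1, the worst-case mistake bound for private online learning in Littlestone dimension $d$ is $d^{3/2}/\varepsilon$, up to factors polylogarithmic in $d$, $T$ and $1/\delta$. Taking $\beta=1/T$ in Theorem 4.1 gives the upper bound in expectation as well. Together with the PAC bound of Moran and Yan (2026), this shows that publishing hypotheses continually can cost a further factor of about $\sqrt d$.

We have not determined the logarithmic factors. The learner is improper and is not claimed to be computationally efficient. The count of lucky epochs uses that the stream is fixed in advance, so the mistake bound does not extend as stated to adaptive adversaries.

## Appendix A: Proof for the result in Section 3

*Proof of Lemma 3.2.* (i) Run the $a$ trees in succession. At most one member of each set is consistent with the answers. Each further query at a point where two remaining candidates differ eliminates at least one, so $a-1$ further queries suffice.

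(ii) Induct on $u$. If $u=0$, then $|F|=1$. Otherwise let $j=\operatorname{Ldim}(F)$ and split $F$ at the root query into two $(u-1)$-separable parts. If one is empty, apply the induction hypothesis. If neither is, one has dimension at most $j-1$, since otherwise $F$ would shatter a tree of depth $j+1$. Hence $|F|\le u^j+u^{j-1}\le(u+1)^j$. ∎

## Appendix B: Proofs for results in Section 4

*Proof of Proposition 4.3.* Write $w_a,L_a,Z_a,\mu,\Phi$ for the quantities defined from $S$, and use primes for a neighbor $S'$. Each mistake count changes by at most one, so (3) gives $w_a\le w'_{a+1}$ and $Z'_a\le Z_{a+1}$. The latter implies $\Phi'\le e^\eta\Phi$.

For any set $E$ of functions, Proposition 4.2 applied to $L_a$ gives
$$
w_a(E\cap L_a)\le w'_{a+1}(E\cap L'_{a+1})+\xi Z'_{a+1}.
$$
Multiplying by $e^{-\eta a}$ and summing yields $\mu(E)\le e^\eta(\mu'(E)+\xi\Phi')$. Therefore
$$
\frac{\mu(E)}{\Phi}\le e^{2\eta}\left(\frac{\mu'(E)}{\Phi'}+\xi\right),
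$$
and $e^{2\eta}\le2$. ∎

*Proof of Proposition 4.4.* The first claim follows from (3). For the second, write $k=k_\ell$ and $\mathcal G=\mathcal G_{s,s'}$. Fix $a$, and let $L=L_{k+K,V_{s'}^a}$.

By (3) and Proposition 4.2,
$$
w_{k+K,V_{s'}^a}(L\cap\mathcal G)\le w_{k,V_s^a}(L_{k,V_s^a}\cap\mathcal G)+\xi Z_{k,V_s^a}.\tag{6}
$$

For $f\in L\setminus\mathcal G$, let $A_f$ be the set of points from $K$ rounds in $s+1,\dots,s'$ on which $f$ errs. Any hypothesis agreeing with $f$ on $A_f$ also errs in those rounds. Thus, for every $A$,
$$
V_{s'}^a[f,A\cup A_f]\subseteq V_s^{a-K}[f,A].
$$
Since $|A_f|\le K$, every level of $f$ for $(k+K,V_{s'}^a)$ is also a level for $(k,V_s^{a-K})$. This is why $k_\ell$ grows by $K$ in each epoch. As $L\setminus\mathcal G$ is $q$-separable,
$$
w_{k+K,V_{s'}^a}(L\setminus\mathcal G)\le Z_{k,V_s^{a-K}}.\tag{7}
$$
Add (6) and (7), multiply by $e^{-\eta a}$, and sum over $a\ge0$:
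$$
\Phi_{\ell+1,s'}\le\big(P_{\ell,s}(\mathcal G)+\xi+e^{-\eta K}\big)\Phi_{\ell,s}.
$$
The factor is at most $1/4+1/16+e^{-2}<1/2$. ∎

## Appendix C: Proofs for results in Section 5

We use an elementary observation. If two mass functions satisfy $P(E)\le e^\varepsilon P'(E)+\delta$ for all $E$, with $\varepsilon\le1$, then
$$
P\{\omega:P(\omega)>e^2P'(\omega)\}\le2\delta.\tag{8}
$$
Indeed, this event satisfies $P(E)\le e^{-1}P(E)+\delta$.

*Proof of Lemma 5.2.* **Privacy.** Fix neighbors $S,S'$ and generate the output from $S$. Applying (8) in both directions shows that
$$
|\ln\pi_p(o_p\mid S)-\ln\pi_p(o_p\mid S')|\le2
$$
except with probability $4\delta$. When this inequality holds, at most two values of $U$ give different values of $\sigma_p$ under $S$ and $S'$.

Computing every $\sigma_p$ from $S'$ instead of $S$ thus changes the tuple with probability at most $m(4\delta+2/W)$; undefined values may be assigned arbitrarily. That computation is a fixed post-processing of the learner's output. The additive privacy parameter is therefore at most $\delta+m(4\delta+2/W)\le7n^{-5}$, where we used $\delta\le1/W$ and $m\le n$.

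**Retained mass.** Fix $\theta$ and $J$. Let $Q^{(i)}$ be the conditional mass function of $\omega_p$ given the first $i$ examples. Averaging the privacy inequality over a replacement for example $i$ and over the later examples gives
$$
Q^{(i)}(E)\le e^\varepsilon Q^{(i-1)}(E)+\delta_1 .
$$
By (8) and a union bound over $i$, with probability at least $1-2n\delta_1$ we have $Q_p(\omega_p\mid S)\le e^{2n}\bar Q_p(\omega_p)$. On that event, (4) gives $C(\omega_p)\le e^{W+2n}\bar Q_p(\omega_p)$. Hence
$$
1-\sum_\omega\psi_p(\omega)=\mathbb E\min\left\{1,\frac{e^{-2W}C(\omega_p)}{\bar Q_p(\omega_p)}\right\}\le2n\delta_1+e^{2n-W}\le0.01 .\qquad∎
$$

*Proof of Lemma 5.3.* Fix $\theta$ and $J$; all expectations are conditional on them. Differentiating the likelihood gives
$$
\nabla\bar Q_p(\omega)=\mathbb E\Big[\mathbf 1\{\omega_p=\omega\}\sum_{i\le n}\zeta_i\Big].
$$
For almost every $\theta$, we have $\nabla\psi_p=\mathbf 1\{\psi_p>0\}\nabla\bar Q_p$.

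Let $v_p(\omega)\in\mathbb R^N$ be the unit vector, supported on $I_p$, in the direction of $\nabla_{I_p}\bar Q_p(\omega)$. Set it to zero if this gradient vanishes or if $\psi_p(\omega)=0$. Define
$$
v=\frac1{\sqrt m}\sum_{p=1}^mv_p(\omega_p),\qquad Y_i=\langle v,\zeta_i\rangle .
$$
The supports are disjoint, so $\|v\|\le1$. The sum in the lemma equals $\sqrt m\sum_i\mathbb EY_i$. It suffices to prove $\mathbb EY_i\le3\varepsilon$.

**Bounding the tail.** If $\psi_p(\omega)>0$, then by (4) the conditional law of $S$ given $\omega_p=\omega$ has density at most $e^{2W}$ relative to its unconditional law. Hoeffding's inequality gives
$$
\mathbb P[\langle v_p(\omega_p),\zeta_i\rangle>y]\le e^{2W-y^2/2}\qquad(y>0).
$$
Put $M=\sqrt{8mW}$. Integrating over $y\ge\sqrt{8W}$ and summing over $p$ yields
$$
\mathbb E(Y_i-M)_+\le\sqrt m\,e^{-2W}.
$$

**Applying privacy.** Replace example $i$ by an independent copy, and compute $v'$ from the resulting augmented transcript. Let $Y'=\langle v',\zeta_i\rangle$, where $\zeta_i$ is the original score. By independence, $\mathbb EY'=0$ and $\mathbb EY'^2\le1$. In particular, $\mathbb EY'_+=\mathbb EY'_-\le1/2$.

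By Lemma 5.2, the laws of $Y_i$ and $Y'$ satisfy the $(\varepsilon,\delta_1)$ privacy inequality in both directions. Integrating their tails over $[0,M]$,
$$
\mathbb E(Y_i)_+\le e^\varepsilon\,\mathbb EY'_++\delta_1M+\sqrt m\,e^{-2W},\qquad
\mathbb E(Y_i)_-\ge e^{-\varepsilon}\,\mathbb EY'_--\frac1M-\delta_1M .
$$
Since $n^3\le M\le3n^{7/2}$ and $\delta_1=7n^{-5}$, for large $d$ we obtain
$$
\mathbb EY_i\le\sinh\varepsilon+42n^{-3/2}+n^{-3}+\sqrt m\,e^{-2W}\le2\varepsilon+\frac1n\le3\varepsilon .\qquad∎
$$
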